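# Four-Dimensional Topological Field Theories over ℂ Are Semisimple

Claude

*Autonomous unpublished manuscript*

**Abstract.** A longstanding aim of higher-dimensional algebra has been to find a 4-dimensional topological field theory that detects smooth structure. We prove that no symmetric monoidal functor from oriented 4-dimensional cobordisms to complex vector spaces does so on closed manifolds. Every such functor is semisimple, with no assumption that it is unitary or extended, and therefore takes equal values on homeomorphic closed oriented 4-manifolds. The same holds over every field of characteristic zero. It follows that an invariant of 2-tangles which extends to such a theory of surfaces in 4-manifolds cannot distinguish topologically isotopic 2-tangles.

## 1 Introduction

Quantum topology in three dimensions is built in two stages. A braided monoidal category with duals gives invariants of tangles, and the best of these invariants extend to topological field theories in the sense of Atiyah [2]. Baez and Langford [3] raised the first stage to four dimensions, characterizing the 2-category of 2-tangles by a universal property, and they ended by asking for examples. Behind this question lay a hope for the second stage, most explicit in the work of Crane and Frenkel [5]. The hope was for a 4-dimensional field theory which, like the Donaldson and Seiberg–Witten invariants, tells apart manifolds that are homeomorphic but not diffeomorphic.

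The known obstructions apply to special classes of theories. Freedman, Kitaev, Nayak, Slingerland, Walker and Wang [10] showed that unitary theories cannot distinguish homeomorphic simply connected closed 4-manifolds. Reutter [23] showed that *semisimple* theories, those for which the algebras $Z(S^3)$ and $Z(S^2\times S^1)$ are semisimple, cannot distinguish homeomorphic closed oriented 4-manifolds. He described the construction of a theory sensitive to smooth structure as a major open problem, and attention has since turned to nonsemisimple constructions [4, 7]. For arbitrary theories, limitations are known for other invariants: see Gripaios and Randal-Williams [14] on Milnor's exotic spheres, and Novey [20] on homotopy types.

Here we settle the problem for complex vector spaces by removing Reutter's hypothesis. **Every 4-dimensional oriented field theory with values in vector spaces over a field of characteristic zero is semisimple, and so takes equal values on homeomorphic closed oriented 4-manifolds.** The precise statement is Theorem 11.

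The starting point is the formula $Z(Y\times S^1)=\dim Z(Y)$. It says that the dimensions of the state spaces of a 4-dimensional theory are themselves the invariants of a 3-dimensional theory. In particular they grow at most exponentially under connected sum. We use this growth bound in two ways.

First, a group presentation determines a closed 4-manifold. The growth bound lets us apply Deligne's theorem [8], which shows that the invariants of these manifolds are computed by a finite-dimensional cocommutative Hopf superalgebra with an integral $\Lambda$ and a cointegral $\lambda$. The cases we need appear in Table 1, where $\pi_n$ is the $n$th Hopf power map. If the Hopf superalgebra has no odd part, the middle two entries are nonzero, and semisimplicity follows. If it has an odd part, the last entry tends to infinity with $n$.

| presentation | 4-manifold | invariant |
|---|---|---|
| $\langle x : x\rangle$ | $S^4$ | $\lambda(\Lambda)=1$ |
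| $\langle x : \ \rangle$ | $S^1\times S^3$ | $\epsilon(\Lambda)$ |
| $\langle\ : 1\rangle$ | $S^2\times S^2$ | $\lambda(1)$ |
| $\langle x : x^n\rangle$ | the spin of $L(n,1)$ | $\lambda(\pi_n\Lambda)$ |

Table 1. Presentations, 4-manifolds and their invariants

Second, we bound the last entry in terms of invariants of $L(n,1)\#(S^1\times S^2)$ in the 3-dimensional theory. The growth bound, applied one dimension lower, forces these invariants to be periodic in $n$. So there is no odd part.

Several tools are borrowed. Studying an invariant through the rank of its gluing matrix follows Freedman, Lovász and Schrijver [11]. The category of presentations is a pointed form of Quinn's category of 2-complexes [21], and the numbers $\lambda(\pi_n\Lambda)$ are a form of the higher indicators of a Hopf algebra [18]. Three times we use a nilpotent element to produce $k!$ independent vectors in a space of exponential dimension. This is the argument by which Etingof and Penneys [9] show that nilpotent endomorphisms have trace zero in braided categories of moderate growth. The periodicity is an analogue of Vafa's theorem [25], and treating the punctured torus as an object goes back to Crane and Yetter [6].

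We make no claim about super vector spaces, positive characteristic, or theories defined on only some cobordisms. Orientability is also essential, since there are field theories that detect exotic nonorientable 4-manifolds [24]; see also [16].

Section 2 proves the growth bound. Section 3 constructs the Hopf superalgebra, and Section 4 bounds the invariants of spun lens spaces. Section 5 proves the main theorem and applies it to 2-tangles and to higher dimensions.

## 2 The Growth of State Spaces

All manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation. We write $\bar Y$ for $Y$ with the opposite orientation, $Y^\circ$ for a connected manifold $Y$ with an open ball removed, and $\#^kY$ for the connected sum of $k$ copies of $Y$.

### 2.1 Field theories and their characters

**Definition 1.** A *$d$-dimensional field theory* is a symmetric monoidal functor $Z$ from the category of closed $(d-1)$-manifolds and diffeomorphism classes of cobordisms to the category of complex vector spaces, with its usual symmetry $v\otimes w\mapsto w\otimes v$.

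We recall some standard consequences [2, 21]. Each $Z(Y)$ is finite-dimensional and carries an action of the mapping class group of $Y$, and
$$Z(Y\times S^1)=\dim Z(Y).\tag{1}$$
For a closed manifold $N$, the functor $Z(-\times N)$ is a field theory of lower dimension. We write $Z'$ for $Z(-\times S^1)$.

For $d\ge2$, the *sphere algebra* $A=Z(S^{d-1})$ is a commutative Frobenius algebra. Its product comes from the ball with two holes, and its counit $\theta$ from the ball. A closed connected $d$-manifold $X$ gives an element $[X]=Z(X^\circ)\in A$, and
$$[S^d]=1,\qquad [X\#X']=[X][X'],\qquad Z(X)=\theta([X]).$$

**Definition 2.** A *character* of $Z$ is an invariant of closed connected $d$-manifolds of the form $\phi(X)=\chi([X])$, where $\chi\colon A\to\mathbb C$ is a unital algebra homomorphism.

A theory has finitely many characters, and each is multiplicative under connected sum. Their values on $X$ are the eigenvalues of multiplication by $[X]$. Thus $[X]$ is invertible if and only if no character vanishes on $X$.

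**Lemma 3.** *Let $\phi$ be a character of $Z$. Let $U_i$ and $V_j$ be connected $d$-manifolds with nonempty boundaries $Y$ and $\bar Y$. There are vectors $u_i\in Z(Y)$ and functionals $v_j$ on $Z(Y)$ with $\phi(U_i\cup_YV_j)=v_j(u_i)$. Hence this matrix has rank at most $\dim Z(Y)$, as does any matrix formed from it by taking linear combinations of rows.*

Proof - Regard $V_j^\circ$ as a cobordism from $Y$ to $S^{d-1}$, and take $u_i=Z(U_i)$ and $v_j=\chi\circ Z(V_j^\circ)$. ∎

**Lemma 4.** *Let $d\ge3$, and let $Y$ be a closed connected $(d-1)$-manifold. Then*
$$\limsup_{k\to\infty}\ \bigl(\dim Z(\#^kY)\bigr)^{1/k}\le\max_\psi|\psi(Y)|,$$
*where $\psi$ runs over the characters of $Z'$. In particular, $\dim Z(\#^kY)$ grows at most exponentially in $k$.*

Proof - By (1) we have $\dim Z(\#^kY)=Z'(\#^kY)=\theta([Y]^k)$, computed in the sphere algebra of $Z'$. The right side of the inequality is the spectral radius of multiplication by $[Y]$. ∎

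### 2.2 Grafting along braids

Let $d$ be 3 or 4, and let $Y$ be a closed connected $(d-1)$-manifold. To *graft* $Y$ onto an oriented framed circle in a $d$-manifold is to replace its tubular neighborhood $D^{d-1}\times S^1$ by $Y^\circ\times S^1$. We graft onto framed arcs in the same way. Grafting onto the standardly framed unknot in $S^d$ gives $\partial(Y^\circ\times D^2)$, called the *spin* of $Y$.

Fix $k\geq1$. For each permutation $\sigma\in S_k$, choose a framed braid $\beta_\sigma$ in $D^{d-1}\times[0,1]$ inducing $\sigma$, all with the same framed endpoints. Let $U_\sigma$ be the result of grafting $Y$ onto every strand. These manifolds have the common boundary $\#^k(Y\#\bar Y)$.

The closed manifold $U_\sigma\cup\bar U_\rho$ is obtained from $S^d$ by grafting $Y$ onto each component of the closure of $\beta_\sigma\beta_\rho^{-1}$. The components correspond to the cycles of $\sigma\rho^{-1}$, and a cycle of length $\ell$ gives a component containing $\ell$ strands of $\beta_\sigma$. Two cases will matter.

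1. If $\sigma=\rho$, the framed braid is trivial, and we get the connected sum of $k$ copies of the spin of $Y$.
2. If $\sigma\ne\rho$, some component contains at least two strands of $\beta_\sigma$.

## 3 A Combinatorial Description of Characters

Throughout this section and the next, $Z$ is a 4-dimensional field theory and $\phi$ is a character of $Z$.

### 3.1 The category $\mathcal P$

A *presentation* consists of a finite set of generators and a finite unordered list of relators, which are elements of the free group on the generators. Repeated and trivial relators are allowed, and may not be discarded.

The category $\mathcal P$ has objects $H^m$ for $m\ge0$. A morphism $H^m\to H^n$ is represented by a triple $(P;a;b)$, where $P$ is a presentation, and $a$ and $b$ are lists of $m$ and $n$ *marked words* in its generators. Triples are identified if they differ by renaming generators, or by the following moves and their inverses.

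1. Replace a relator by its inverse or by a conjugate.
2. Multiply a relator or a marked word by a conjugate of another relator.
3. Add a generator $y$ and a relator $yw^{-1}$, where $w$ is a word in the old generators.

These moves allow *elimination*: if a generator occurs exactly once in some relator, we may solve for it, substitute the answer everywhere else, and delete the generator and that relator.

The composite of $(P;a;b)$ followed by $(Q;a';b')$ has the generators and relators of $P$ and $Q$, the new relators $b_i{a'_i}^{-1}$, and the marked words $a$ and $b'$. This respects the moves and is associative. Tensor product is disjoint union, with the lists of marked words concatenated.

For words $w_1,\dots,w_n$ in $x_1,\dots,x_m$, write
$$(x_1,\dots,x_m)\mapsto(w_1,\dots,w_n)$$
for the morphism with generators $x_i$, no relators, and these two lists of marked words. By elimination, such morphisms compose by substitution. Among them are identities and symmetries that make $\mathcal P$ a symmetric monoidal category with unit $H^0$.

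The object $H=H^1$ is self-dual. The unit and counit both have the presentation $\langle x:\ \rangle$ with marked words $x,x$, and the triangle identities follow by elimination. The trace of an endomorphism $(P;a;b)$ is obtained by adjoining the relators $b_ia_i^{-1}$ to $P$.

The group axioms make $H$ a cocommutative Hopf algebra in $\mathcal P$, with
$$\mu\colon(x,y)\mapsto xy,\qquad \eta\colon()\mapsto1,\qquad \Delta\colon x\mapsto(x,x),\qquad \epsilon\colon x\mapsto(),$$
and antipode $x\mapsto x^{-1}$. For $n\geq 1$, the morphism $\pi_n\colon x\mapsto x^n$ is the $n$-fold coproduct followed by the $n$-fold product.

Let $\Lambda\colon H^0\to H$ be the presentation $\langle x:\ \rangle$ with marked word $x$. Let $\lambda\colon H\to H^0$ be the empty presentation with marked word $1$. Then
$$\mu\circ(\mathrm{id}\otimes\Lambda)=\Lambda\circ\epsilon,\qquad(\lambda\otimes\mathrm{id})\circ\Delta=\eta\circ\lambda,\qquad\lambda\circ\Lambda=\mathrm{id}.\tag{2}$$
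The first equation is the change of generators from $x,y$ to $x,xy$, which is move 3 followed by elimination. The other two follow by elimination. Similarly,
$$\epsilon\circ\Lambda=\langle x:\ \rangle,\qquad\lambda\circ\eta=\langle\ :1\rangle,\qquad\lambda\circ\pi_n\circ\Lambda=\langle x:x^n\rangle.\tag{3}$$

### 3.2 From presentations to 4-manifolds

For a presentation $P$, let $N(P)$ be a 5-dimensional handlebody that admits a spin structure and has one 0-handle, a 1-handle for each generator, and a 2-handle attached along each relator. Set $M(P)=\partial N(P)$. This construction is classical; compare [1].

**Lemma 5.** *The manifold $M(P)$ depends only on the endomorphism of $H^0$ represented by $P$, and $M(P\otimes Q)=M(P)\#M(Q)$. Moreover, there are connected 4-manifolds $U_f$ for $f\colon H^0\to H^n$ and $V_g$ for $g\colon H^n\to H^0$ such that*
$$M(g\circ f)=U_f\cup_{\#^n(S^1\times S^2)}V_g .$$

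Proof - Homotopic links in a 4-manifold are isotopic, so the relators determine the attaching circles. Each circle has two framings, and a given spin structure on the 1-handlebody extends over the 2-handle for exactly one of them. Any two spin structures on the 1-handlebody differ by twisting some 1-handles, which acts trivially on the fundamental group. So $N(P)$ exists and is unique.

Move 1 does not change the attaching circles. Move 2 is a handle slide, and move 3 creates a cancelling pair. Tensor product is boundary connected sum of handlebodies. This proves the first sentence.

Now fix a spin structure on the boundary connected sum $B$ of $n$ copies of $S^1\times D^3$. Represent $f$ by a presentation $P$ with marked words $b_i$, and choose a spin structure on $N(P)$. Embed $B$ in $\partial N(P)$, away from the 2-handles, so that its 1-handles read the words $b_i$. By adjusting their framings we make this embedding preserve spin structures. Represent $g$ by $Q$ with marked words $a_i$, and embed $\bar B$ in $\partial N(Q)$ in the same way. Let $U_f$ and $V_g$ be the complements of the interiors of these copies of $B$.

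Join $N(P)$ to $N(Q)$ by $B\times[0,1]$. This adds a 1-handle connecting the two 0-handles, and $n$ 2-handles attached along the words $b_ia_i^{-1}$. The result is spin, so it is $N(g\circ f)$. Its boundary is $U_f\cup V_g$. ∎

We write $\phi(P)$ for $\phi(M(P))$, and set
$$\nu_n=\phi(\langle x:x^n\rangle)\qquad(n\ge1).$$
The manifolds in Table 1 are easily identified. For the last, $L(n,1)^\circ\times D^2$ is a spin handlebody with one 1-handle and one 2-handle attached along $x^n$. Thus $\nu_n$ is the value of $\phi$ on the spin of $L(n,1)$.

### 3.3 $\phi$ comes from a Hopf superalgebra

We use Deligne's theorem in the following form [8, Proposition 0.5 and Théorème 0.6]. Let $\mathcal A$ be a $\mathbb C$-linear abelian rigid symmetric monoidal category, with $\mathrm{End}(1)=\mathbb C$, that is generated as a tensor category by finitely many objects. Suppose that for each object $X$ the length of $X^{\otimes k}$ grows at most exponentially in $k$. Then $\mathcal A$ admits a $\mathbb C$-linear symmetric monoidal functor to finite-dimensional super vector spaces.

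**Lemma 6.** *There is a symmetric monoidal functor $\omega$ from $\mathcal P$ to finite-dimensional super vector spaces that sends each endomorphism $P$ of $H^0$ to the scalar $\phi(P)$.*

Proof - Allow complex linear combinations of morphisms in $\mathcal P$. Call $f\colon H^m\to H^n$ *negligible* if $\phi(\mathrm{tr}(g\circ f))=0$ for all $g\colon H^n\to H^m$. The negligible morphisms form a tensor ideal, by the cyclicity of the trace and the existence of partial traces. Divide by this ideal, and then adjoin finite direct sums and images of idempotents. Call the result $\mathcal A$.

The category $\mathcal A$ is rigid and symmetric, and is generated by $H$. Since $\phi$ is multiplicative, each $P\colon H^0\to H^0$ becomes the scalar $\phi(P)$, and $\mathrm{End}(1)=\mathbb C$. The pairing $\mathrm{tr}(g\circ f)$ is nondegenerate by construction, and it remains so on sums and summands.

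By duality, $\mathrm{Hom}(H^m,H^n)\cong\mathrm{Hom}(H^0,H^{m+n})$ in $\mathcal A$. The dimension of this space is the rank of the matrix $\phi(g\circ f)$, where $f\colon H^0\to H^{m+n}$ and $g\colon H^{m+n}\to H^0$. By Lemmas 3 and 5, this rank is at most $\dim Z(\#^{m+n}(S^1\times S^2))$. Every object $X$ of $\mathcal A$ is a summand of a finite sum of powers of $H$. So Lemma 4 shows that $\dim\mathrm{End}(X^{\otimes k})$ grows at most exponentially in $k$.

We claim that a nilpotent $z\in\mathrm{End}(X)$ has trace zero. If not, replace $z$ by its highest power with nonzero trace, so that $\mathrm{tr}(z)\neq0$ and $\mathrm{tr}(z^\ell)=0$ for $\ell\ge2$. For $\sigma,\rho\in S_k$, the trace of $\rho^{-1}\circ\sigma\circ z^{\otimes k}$ is the product of the numbers $\mathrm{tr}(z^\ell)$ over the cycle lengths $\ell$ of $\rho^{-1}\sigma$. It is therefore nonzero exactly when $\sigma=\rho$. This gives $\dim\mathrm{End}(X^{\otimes k})\ge k!$ for all $k$, a contradiction.

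If $z$ lies in the Jacobson radical of $\mathrm{End}(X)$, then every $yz$ is nilpotent. Hence $\mathrm{tr}(yz)=0$ for all $y$, and $z=0$. Thus every endomorphism algebra is finite-dimensional and semisimple. An idempotent-complete additive category with this property is semisimple abelian [17, Lemma 2].

Finally, the length of $X^{\otimes k}$ is at most $\dim\mathrm{End}(X^{\otimes k})$. So Deligne's theorem applies to $\mathcal A$, and we compose the functor it provides with $\mathcal P\to\mathcal A$. ∎

**Theorem 7.** *There are a finite group $G$ and a representation $V$ of $G$, of some finite dimension $r\ge0$, such that for all $n\ge1$,*
$$\nu_n=n^r\cdot\bigl|\{g\in G: g^n=1\text{ and }g\text{ acts trivially on }V\}\bigr|.$$
*In particular $\nu_n$ is an integer and $\nu_n\ge n^r$. If $r=0$, then $\phi(S^1\times S^3)\,\phi(S^2\times S^2)=|G|$.*

Proof - By Lemma 6, $\omega(H)$ is a finite-dimensional cocommutative Hopf superalgebra over $\mathbb C$. Kostant's theorem [19, Theorem 3.3] says that a cocommutative Hopf superalgebra is the smash product of the group algebra of its grouplike elements with the enveloping algebra of its primitive elements. Finite-dimensionality forces the group $G$ to be finite and the space $V$ of primitives to be purely odd. Hence
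$$\omega(H)=\mathbb C[G]\ltimes\textstyle\bigwedge V .$$
Let $r=\dim V$, and let $\alpha$ span $\bigwedge^rV$, with $\alpha=1$ if $r=0$. We drop $\omega$ from the notation for morphisms.

By (2), $y\Lambda=\epsilon(y)\Lambda$ for all $y$. Taking $y\in V$ shows that $\Lambda$ is a linear combination of the elements $g\alpha$. Taking $y\in G$ then shows that
$$\Lambda=c\sum_{g\in G}g\alpha$$
for some scalar $c$.

Next, $\Delta(g\alpha)$ equals $g\alpha\otimes g$ plus terms whose second factor has positive exterior degree. So the second equation of (2) gives $\lambda(g\alpha)g=\lambda(g\alpha)1$, and $\lambda(g\alpha)=0$ for $g\ne1$. The third equation gives $c\lambda(\alpha)=1$.

To compute $\pi_n(g\alpha)$, take the $n$-fold coproduct, multiply, and move each copy of $g$ to the left. The result is $g^n$ times the image of $\alpha$ under the algebra endomorphism of $\bigwedge V$ that acts on $V$ by $1+g^{-1}+\dots+g^{-(n-1)}$. Thus
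$$\pi_n(g\alpha)=\det\nolimits_V\bigl(1+g^{-1}+\dots+g^{-(n-1)}\bigr)\,g^n\alpha .$$
By (3), $\nu_n=\lambda(\pi_n\Lambda)$ is the sum of these determinants over the elements with $g^n=1$. For such an element, the operator is $n$ times the projection onto the fixed subspace of $g$. Its determinant is $n^r$ if $g$ acts trivially on $V$, and zero otherwise. This proves the formula for $\nu_n$.

If $r=0$, then (3) gives $\phi(S^1\times S^3)=\epsilon(\Lambda)=c|G|$ and $\phi(S^2\times S^2)=\lambda(1)=c^{-1}$. ∎

## 4 A Topological Bound on Characters

We now show that the numbers $\nu_n$ are bounded. The main work takes place in the 3-dimensional theory $Z'$.

### 4.1 Lens space invariants of $Z'$ are periodic

**Lemma 8.** *The eigenvalues of a Dehn twist of the torus, acting on $Z'(T^2)$, are roots of unity.*

Proof - We have $Z'(T^2)=Z(T^3)$, on which $SL(3,\mathbb Z)$ acts. A Dehn twist acts as a conjugate of the elementary matrix $e_{13}$. This matrix is the commutator of $e_{12}$ and $e_{23}$, and commutes with both. So each generalized eigenspace of $e_{13}$ is preserved by $e_{12}$ and $e_{23}$, and $e_{13}$ has determinant 1 on it. The eigenvalue is therefore a root of unity. ∎

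**Lemma 9.** *Let $\psi$ be a character of $Z'$. Then $\psi$ takes only finitely many values on the manifolds $L(n,1)\#(S^1\times S^2)$, for $n\ge1$, and their mirror images.*

Proof - Let $F=(T^2)^\circ$, and let $\tau$ be the Dehn twist along a nonseparating curve $a$ in the interior of $F$. Suppose $K$ is an oriented framed knot in a closed connected 3-manifold $M$. For $j\in\mathbb Z$, form $M(K,j)$ by grafting $T^2$ onto $K$, cutting the new copy of $F\times S^1$ along a fiber, and regluing by $\tau^j$. Regluing along several fibers of one graft has the same effect as regluing along a single fiber with the sum of the exponents.

For a Laurent polynomial $p=\sum_jp_jt^j$, put
$$\langle M,K,p\rangle=\sum_jp_j\,\psi(M(K,j)).$$
Let $J\subseteq\mathbb C[t^{\pm1}]$ be the ideal of all $p$ such that $\langle M,K,t^ip\rangle=0$ for every $M$, $K$ and $i$.

*Step 1: $J$ contains a nonzero polynomial whose roots are roots of unity.* Regluing by $\tau^j$ is Dehn surgery on a copy of $a$ in $M(K,0)$. More precisely, we remove a solid torus neighborhood of this copy and put it back by $T^j$, where $T$ is a fixed Dehn twist of its boundary. By Lemma 3,
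$$\psi(M(K,j))=v\bigl(Z'(T)^ju\bigr)$$
for a vector $u\in Z'(T^2)$ and a functional $v$ that do not depend on $j$. So $J$ contains the characteristic polynomial of $Z'(T)$, and Lemma 8 applies.

*Step 2: if $p^2\in J$, then $p\in J$.* Suppose not. After multiplying $p$ by a power of $t$, we have $c=\langle M,K,p\rangle\ne0$ for some $M$ and $K$.

Use the construction of Section 2.2 with $d=3$ and $Y=T^2$, and modify $U_\sigma$ as follows. Before grafting, form the connected sum of each strand with the framed pair $(M,K)$. After grafting, reglue the $i$th strand by $\tau^{j_i}$. Call the result $U_\sigma(j_1,\dots,j_k)$. Its boundary is still $\#^{2k}T^2$. Define a $k!\times k!$ matrix by
$$Q_{\sigma\rho}=\sum_{j_1,\dots,j_k}p_{j_1}\cdots p_{j_k}\ \psi\bigl(U_\sigma(j_1,\dots,j_k)\cup\bar U_\rho\bigr).$$

If $\sigma=\rho$, the manifold in this sum is $M(K,j_1)\#\cdots\#M(K,j_k)$. Hence $Q_{\sigma\sigma}=c^k$.

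If $\sigma\ne\rho$, some component $K'$ of the closed braid contains $\ell\ge2$ strands of $\beta_\sigma$. Fix the exponents on all other strands, and carry out the grafting and regluing on all other components. This leaves $K'$ in a closed connected manifold $M'$. Exponents along $K'$ add, so the sum over the remaining exponents is a multiple of $\langle M',K',p^\ell\rangle$. This vanishes because $p^\ell\in J$. Hence $Q_{\sigma\rho}=0$.

Thus $Q$ has rank $k!$. By Lemma 3 its rank is at most $\dim Z'(\#^{2k}T^2)$, which grows at most exponentially by Lemma 4 applied to $Z'$. This is a contradiction.

*Step 3.* By Steps 1 and 2, $J$ is generated by a squarefree polynomial whose roots are roots of unity. So $J$ contains $t^N-1$ for some $N\ge1$, and $\psi(M(K,j))$ is periodic in $j$.

Take $K$ to be the 0-framed unknot in $M=S^3$. Then $M(K,0)=\partial(F\times D^2)=\#^2(S^1\times S^2)$, and $a$ is the core circle of one summand. The surgery in Step 1 turns that summand into a lens space. For $j=\pm n$ we obtain $L(n,1)\#(S^1\times S^2)$ and its mirror image. ∎

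### 4.2 The numbers $\nu_n$ are bounded

**Lemma 10.** *The sequence $\nu_1,\nu_2,\dots$ is bounded.*

Proof - Fix $n$. Write $L=L(n,1)$ and $\nu=\nu_n$, which is a positive integer by Theorem 7. Use the construction of Section 2.2 with $d=4$ and $Y=L$.

We first identify $U_\sigma\cup\bar U_\rho$. Every link of circles in $S^4$ is trivial. So this manifold is a connected sum, over the cycles of $\sigma\rho^{-1}$, of manifolds obtained by grafting $L$ onto a framed unknot.

The two framings of the unknot give the same manifold. Indeed, the circle action $(z,w)\mapsto(e^{is}z,w)$ on $S^3$ descends to $L$, and near the image of a point with $z=0$ it is the standard rotation of a 3-ball. Remove this ball. The diffeomorphism $(y,s)\mapsto(s\cdot y,s)$ of $L^\circ\times S^1$ then realizes the change of framing on the boundary.

Each summand is therefore the spin of $L$, and
$$\phi(U_\sigma\cup\bar U_\rho)=\nu^{\,\mathrm{cyc}(\sigma\rho^{-1})},\tag{4}$$
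where $\mathrm{cyc}$ counts cycles.

The right side of (4) is the trace of $\sigma\rho^{-1}$ on $(\mathbb C^\nu)^{\otimes k}$. So (4) is the Gram matrix of the permutation operators for the Hilbert–Schmidt inner product, and its rank is the dimension of their span. The standard basis of $(\mathbb C^\nu)^{\otimes k}$ falls into at most $(k+1)^\nu$ orbits under $S_k$. Applying the operators to a vector in the largest orbit shows that the rank is at least $\nu^k/(k+1)^\nu$.

Now take the boundary connected sum of each $U_\sigma$ with $2k$ copies of $S^1\times D^3$, and of each $\bar U_\rho$ with $2k$ copies of $D^2\times S^2$. Since
$$(S^1\times D^3)\cup_{S^1\times S^2}(D^2\times S^2)=S^4,$$
the closed manifolds in (4) do not change. The common boundary, however, becomes $\#^kY_n$, where
$$Y_n=\bigl(L\#(S^1\times S^2)\bigr)\ \#\ \bigl(\bar L\#(S^1\times S^2)\bigr).$$
Lemma 3 gives $\nu^k/(k+1)^\nu\le\dim Z(\#^kY_n)$. Taking $k$th roots and applying Lemma 4, we obtain
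$$\nu_n\le\max_\psi\ \bigl|\psi\bigl(L\#(S^1\times S^2)\bigr)\bigr|\cdot\bigl|\psi\bigl(\bar L\#(S^1\times S^2)\bigr)\bigr| .$$
There are finitely many characters $\psi$ of $Z'$. By Lemma 9, the right side is bounded independently of $n$. ∎

## 5 The Semisimplicity of Field Theories

### 5.1 Dimension four

The space $Z(S^2\times S^1)$ carries two natural products. It is the sphere algebra of $Z(-\times S^1)$, and also that of $Z(S^2\times-)$. We treat both.

Two connected cobordisms with the same boundary are *stably diffeomorphic* if they become diffeomorphic relative to the boundary after connected sum with the same number of copies of $S^2\times S^2$. Gompf [13] proved that closed connected 4-manifolds related by an orientation-preserving homeomorphism are stably diffeomorphic.

We can now prove our main result.

**Theorem 11.** *Let $Z$ be a 4-dimensional field theory.*

1. *The elements $[S^1\times S^3]$ and $[S^2\times S^2]$ of $Z(S^3)$ are invertible.*
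2. *The algebra $Z(S^3)$ is semisimple, and so is $Z(S^2\times S^1)$ with either product.*
3. *If $W$ and $W'$ are stably diffeomorphic connected cobordisms, then $Z(W)=Z(W')$.*
4. *If closed 4-manifolds $X$ and $X'$ are related by an orientation-preserving homeomorphism, then $Z(X)=Z(X')$.*

*The same holds with $\mathbb C$ replaced by any field of characteristic zero.*

Proof - 1. Let $\phi$ be any character. Theorem 7 gives $\nu_n\ge n^r$, so Lemma 10 forces $r=0$. By Theorem 7 again, $\phi$ is nonzero on $S^1\times S^3$ and on $S^2\times S^2$. Since this holds for every character, both elements are invertible.

2. Put $A=Z(S^3)$ and $h=[S^1\times S^3]$. For $y\in A$, the number $\theta(hy)$ is the trace of multiplication by $y$. If $y$ is nilpotent, then $\theta(hyy')=0$ for all $y'$. Hence $hy=0$, and so $y=0$. Thus $A$ is semisimple.

Now let $(a,b)$ be $(2,1)$ or $(1,2)$, and let $R=Z(S^a\times S^b)$ be the sphere algebra of $Z(-\times S^b)$. The punctured manifold $(D^{a+1}\times S^b)^\circ$ gives a map $\kappa\colon R\to A$, and the counit of $R$ is $\theta\circ\kappa$. Suppose that $x\in R$ satisfies $x^2=0$. We show that $\kappa(x)=0$.

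Use the construction of Section 2.2 with $Y=S^a\times S^b$. Choose a ball $D^a\subset S^a$ such that $D^a\times S^b$ lies in the interior of $Y^\circ$. Each grafted strand of $U_\sigma$ contains a copy of $(D^a\times[0,1])\times S^b$. From each we remove $D^{a+1}\times S^b$, where $D^{a+1}$ is a small ball in the first factor. Inserting $x$ at each of the $k$ new boundary components gives a vector $u_\sigma\in Z(\#^k(Y\#\bar Y))$. Fix a homomorphism $\chi\colon A\to\mathbb C$, and put
$$Q_{\sigma\rho}=\chi\bigl(Z(\bar U_\rho^\circ)\,u_\sigma\bigr).$$

If $\sigma\ne\rho$, two of the small balls lie in the same connected manifold $D^a\times S^1$, and so lie in a larger ball. Together they contribute $x^2$, so $Q_{\sigma\rho}=0$.

If $\sigma=\rho$, we have a connected sum of $k$ copies of the spin of $Y$, with one insertion in each. The manifold $Y^\circ$ is $D^a\times S^b$ with an $a$-handle attached along $\partial D^a\times\{\mathrm{pt}\}$. After taking the product with $D^2$, this handle is trivially attached, away from the sphere at which $x$ is inserted. Hence the spin of $Y$ is
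$$(S^{a+1}\times S^b)\ \#\ (S^a\times S^{b+1}),$$
with the insertion at $\{\mathrm{pt}\}\times S^b$ in the first summand. It follows that
$$Q_{\sigma\sigma}=\bigl(\chi(\kappa(x))\,\chi([S^a\times S^{b+1}])\bigr)^k .$$

The rank of $Q$ grows at most exponentially by Lemma 4, so these diagonal entries vanish. By part 1, $\chi(\kappa(x))=0$. Since $\chi$ was arbitrary and $A$ is semisimple, $\kappa(x)=0$.

The same argument applies to $xy$ for every $y\in R$. So the counit of $R$ vanishes on the ideal $xR$, and $x=0$. Thus $R$ has no nonzero nilpotents, and is semisimple.

3. Put $s=[S^2\times S^2]$, and suppose $W$ and $W'$ become diffeomorphic after $k$ stabilizations. We may assume that the diffeomorphism matches two chosen interior balls. Remove these balls and insert $s^{-k}$ at the new boundary spheres. The two resulting maps are equal, and they are $Z(W)$ and $Z(W')$.

4. Apply Gompf's theorem and part 3 to each component.

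Finally, the cobordism category is equivalent to a countable category. So a theory over a field of characteristic zero is defined over a countable subfield, which embeds in $\mathbb C$. Each of the four assertions is preserved and reflected by extension of scalars in characteristic zero. ∎

Parts 3 and 4 are deduced from part 1 as in Reutter's paper [23]. What is new is that parts 1 and 2 hold for every theory.

### 5.2 2-Tangles

By a *field theory of pairs* we mean a symmetric monoidal functor to complex vector spaces from the following category. Its objects are closed 3-manifolds containing a possibly empty unoriented link. Its morphisms are 4-dimensional cobordisms containing a possibly empty, properly embedded, unoriented surface, up to diffeomorphism relative to the boundary.

After rounding corners, a 2-tangle $S$ in the sense of [3] is a surface in $D^4$. A field theory of pairs therefore assigns to it a vector $Z(D^4,S)\in Z(S^3,\partial S)$.

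**Theorem 12.** *Let $Z$ be a field theory of pairs, and let $W$ be a simply connected 4-manifold. If two smooth properly embedded surfaces $S,S'\subset W$ are topologically isotopic relative to the boundary, then $Z(W,S)=Z(W,S')$. In particular, $Z$ does not distinguish topologically isotopic 2-tangles.*

Proof - Galvin [12] proved that such surfaces become smoothly isotopic, relative to the boundary, in $W\#(\#^k(S^2\times S^2))$ for some $k$. Here the sums are formed away from both surfaces. Restricted to empty links and surfaces, $Z$ is a 4-dimensional field theory, so $s=[S^2\times S^2]$ is invertible. Remove a ball from the complement of each surface and insert $s^{-k}$, as in part 3 of Theorem 11. ∎

The same proof applies to theories of oriented links and surfaces when $S$ and $S'$ are disks. Hayden and Sundberg [15] found topologically isotopic disks in $D^4$ that induce different maps on Khovanov homology. Consequently complex Khovanov homology, with its cobordism maps and its gradings forgotten, does not extend to a field theory of oriented pairs.

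### 5.3 Higher dimensions

**Theorem 13.** *The sphere algebra of every field theory of dimension $d\ge4$ is semisimple. If $d=2q$ is even, then $[S^q\times S^q]$ is invertible. Hence the theory does not distinguish connected cobordisms that become diffeomorphic after connected sum with equally many copies of $S^q\times S^q$.*

Proof - By Theorem 11 we may assume $d\ge5$. Let $A=Z(S^{d-1})$. The manifold $(D^4\times S^{d-4})^\circ$ gives an algebra homomorphism from $A$ to the sphere algebra of the 4-dimensional theory $Z(-\times S^{d-4})$. It has a linear left inverse given by $(S^3\times D^{d-3})^\circ$, because these two manifolds glue to a twice-punctured $S^d$. So $A$ embeds in a commutative semisimple algebra, and is itself semisimple.

The remaining step is the argument of [23, 24]. Let $d=2q\ge6$ and $s=[S^q\times S^q]$. The theory $Z(-\times S^{q-1})$ has dimension $q+1\geq4$, so its sphere algebra $R=Z(S^q\times S^{q-1})$ is semisimple. The manifold $(S^q\times D^q)^\circ$ gives a map $v\colon A\to R$, which is injective by the same gluing argument.

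The manifold that computes $v(y)v(y)$ comes from $D^{q+1}\times S^{q-1}$ by surgery on two parallel copies of $S^{q-1}$. The first surgery gives $S^q\times D^q$. The second sphere then bounds a framed disk, so the second surgery adds a summand $S^q\times S^q$. Hence $v(y)^2=v(sy^2)$.

If $sy=0$, it follows that $v(y)^2=0$, so $v(y)=0$ and $y=0$. Thus $s$ is invertible. The last assertion follows as in part 3 of Theorem 11. ∎

## 6 Conclusions

Atiyah's axioms for complex vector spaces already imply semisimplicity in dimension four. No Hopf category, state sum or other construction can therefore yield a theory of this kind that detects exotic closed oriented 4-manifolds. A theory that does so must depart from Definition 1, and the proof shows where a departure could help.

First, one may change the target category. We used equation (1) as an equality of integers, both for $Z$ and for $Z'$. For super vector spaces it computes only the difference of two dimensions, and in characteristic $p$ only a residue modulo $p$. In either case our proof of Lemma 4 is lost. Floer homology carries a parity grading, and Theorem 11 shows that in characteristic zero such a grading cannot simply be forgotten.

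Second, one may give up some cobordisms, or allow infinite-dimensional state spaces. Equation (1) is then unavailable. The noncompact theories of [4] take the first route. The skein modules with which Ren and Willis [22] detect exotic compact 4-manifolds take the second.

Finally, Theorem 12 bears on the search for examples proposed in [3]. It places no restriction on braided monoidal 2-categories with duals as such. It says that an example whose 2-tangle invariant detects smooth structure cannot extend to a complex field theory of pairs. For such examples, the passage from tangle invariants to field theories that works in three dimensions has no direct counterpart in four.
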